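# Smooth mod $p$ representations of $p$-adic $\mathrm{GL}_d$ are not locally coherent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Emerton, Gee and Hellmann conjectured that the category of smooth $p$-power torsion representations of $\mathrm{GL}_d(F)$ is locally coherent. We disprove this for every prime $p$ and every finite extension $F/\mathbb Q_p$. It fails for $d\ge4$ if $F\neq\mathbb Q_p$, and for $d\ge 6$ if $F=\mathbb Q_p$. The proof uses derived ordinary parts to show that certain compact inductions are proper subquotients of themselves.

## 1. Introduction

Let $F/\mathbb Q_p$ be a finite extension, with ring of integers $\mathcal O_F$, uniformizer $\varpi$ and residue field $\mathbb F_q$. A category of smooth representations is *locally coherent* if every finitely generated subrepresentation of a finitely presented representation is finitely presented. Equivalently, the finitely presented representations form an abelian subcategory.

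In order to state their categorical $p$-adic Langlands conjecture, Emerton, Gee and Hellmann make the following conjecture. Here $\mathcal O$ is the ring of integers of a finite extension of $\mathbb Q_p$.

**Conjecture** [EGH, Conjecture 6.1.4]. *The category of smooth $\mathcal O$-linear representations of $\mathrm{GL}_d(F)$ is locally coherent.*

### Previous results

- Shotton [Sho, Theorem 1.2] proved local coherence mod $p$ for $\mathrm{SL}_2(F)$, and for $\mathrm{GL}_2(F)$ when the centre acts locally finitely.
- For $\mathrm{GL}_2(\mathbb Q_p)$, with $p\ge5$ and a fixed central character, the category is locally noetherian [DEG].
- Timmins [Tim] proved that the augmented Iwasawa algebra of $\mathrm{GL}_d(F)$ is coherent exactly when $d\le2$. For $d\geq 3$ this does not decide the conjecture, which concerns only the smooth modules. The conjecture is still recorded as an expectation in [SS].
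- For $F\ne\mathbb Q_p$, irreducible supersingular representations of $\mathrm{GL}_2(F)$ are not finitely presented [Sch, Wu], so the category is not locally noetherian.
- For $d\ge3$, $F$ unramified and $p$ large, some universal supersingular representations are non-admissible and of infinite length [FLLMR].

### New results

**Theorem A.** *Let $k$ be any field of characteristic $p$, and let $G$ be the group of $F$-points of a split connected reductive group. Assume that either*

1. *$F\neq\mathbb Q_p$ and $G$ has a Levi subgroup of type $A_1\times A_1$ (this is automatic in semisimple rank $\geq 3$), or*
2. *$F=\mathbb Q_p$ and $G$ has a Levi subgroup of type $A_2\times A_2$.*

*Then some finitely presented smooth $k$-representation of $G$, with trivial central character, has a finitely generated subrepresentation that is not finitely presented.*

A representation over the residue field of $\mathcal O$ is finitely generated, or finitely presented, if and only if it is so as a smooth $\mathcal O$-linear representation. Hence **the conjecture is false for $d\ge4$ when $F\ne\mathbb Q_p$, and for $d\ge6$ when $F=\mathbb Q_p$.**

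We do not decide the case $d=3$, or the cases $d=4,5$ over $\mathbb Q_p$. Theorem A also does not rule out a categorical correspondence on the thick subcategory generated by compact inductions.

Call a smooth representation $V$ *self-similar* if it is finitely presented and there are a subrepresentation $W\subset V$ and a surjection $W\to V$ with nonzero kernel. The main step is the following.

**Theorem B.** *Take coefficients in $\mathbb F_q$.*

1. *If $F\ne\mathbb Q_p$, then $\operatorname{c-Ind}_{\mathrm{PGL}_2(\mathcal O_F)}^{\mathrm{PGL}_2(F)}\sigma$ is self-similar for some irreducible $\sigma$.*
2. *For every $p$, the representation $\operatorname{c-Ind}_{\mathrm{PGL}_3(\mathbb Z_p)}^{\mathrm{PGL}_3(\mathbb Q_p)}\mathrm{St}$ is self-similar. Here $\mathrm{St}$ is the Steinberg representation of $\mathrm{PGL}_3(\mathbb F_p)$.*

**Corollary C.** *For every $p$ and every $d\ge3$, the category of smooth mod $p$ representations of $\mathrm{GL}_d(\mathbb Q_p)$ with trivial central character is not locally noetherian.*

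### Method and credit

Hauseux [Ha1, Ha2] computes Emerton's derived ordinary parts [Em] of a principal series through the Bruhat filtration. In degree one he finds zero if $F\ne\mathbb Q_p$, and one character for each simple root if $F=\mathbb Q_p$. He uses this to classify extensions, which he builds on small Levi subgroups and then induces.

We use the same computation differently. A compact induction sits as a lattice in a universal principal series, and its first derived ordinary part can be larger than Hauseux's formula allows for the principal series. The excess forces another compact induction to appear in the quotient. Iterating gives Theorem B. Two self-similar representations then give a failure of coherence on a product group, and we transport it to $G$ by parabolic induction.

Counting ranks of unipotent cohomology under the Hecke action goes back to Schraen [Sch]. The computations of §3 are versions of results of Hauseux and of Heyer [He1, He2]. Lemmas 4.1–4.3 and 5.1 adapt arguments of Herzig [Her2, Her3] and Emerton [Em]. We prove all of these in the form needed. Proposition 2.1 is in the spirit of Stallings's proof that a product of two free groups is incoherent, and of Bavula's incoherent tensor products of algebras.

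## 2. From self-similarity to incoherence

All representations are smooth. Let $H$ be a locally profinite group. A representation of $H$ is *finitely generated* if it is a quotient of a finite sum of representations $k[H/C]$, with $C$ compact open. It is *finitely presented* if it is the quotient of such a sum by a finitely generated subrepresentation. We use two standard facts.

**(F1)** *A surjection from a finitely generated $\pi'$ onto a finitely presented $\pi$ has finitely generated kernel.*

Indeed, $\operatorname{Hom}_H(\pi,-)$ commutes with filtered colimits. Write the kernel $Y$ as the union of its finitely generated subrepresentations $Y_i$. Then $\pi'/Y_i\to\pi$ splits for some $i$, so $Y/Y_i$ is finitely generated.

**(F2)** *The compact induction of a finite-dimensional representation of a compact open subgroup is finitely presented. Finite generation and finite presentation are each preserved by:*

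- *exterior tensor products;*
- *extension of scalars, and restriction of scalars along a finite extension;*
- *restriction to an open subgroup of finite index;*
- *inflation along an open surjection with compactly generated kernel.*

By exactness it suffices to check these on the representations $k[H/C]$. For inflation, note that $k[H/S]$ is finitely presented whenever $S$ is generated by a compact open subgroup and finitely many further elements.

Let $V$ be self-similar, with $f:W\to V$ surjective and not injective. We may assume that $W$ is finitely generated: replace it by the subrepresentation generated by lifts of generators of $V$ and by one nonzero element of $\ker f$. Let $\iota:W\to V$ be the inclusion.

**Proposition 2.1.** *The kernel $E$ of*
$$\Delta=f\otimes\iota-\iota\otimes f:\ W\otimes_k W\longrightarrow V\otimes_k V$$
*is not finitely generated as a representation of $H\times H$.*

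*Proof.* View all tensor products inside $V\otimes V$. Put $f_1=f\otimes1$ on $W\otimes V$ and $f_2=1\otimes f$ on $V\otimes W$. For $x\in E$ set
$$\varphi(x)=f_1x=f_2x\ \in\ (V\otimes W)\cap(W\otimes V)=W\otimes W.$$
Then $f_1\varphi(x)=(f\otimes f)x=f_2\varphi(x)$, so $\varphi$ is an $H\times H$-equivariant endomorphism of $E$. It has three properties.

*It is not injective*, because it kills $\ker f\otimes\ker f\neq0$.

*It is surjective.* Choose a $k$-linear section $s:V\to W$ of $f$. For $y\in E$ put
$$x=(s\otimes1)y+(1\otimes s)y-(s\otimes s)\varphi(y)\in W\otimes W.$$
Then $f_1x=y+(1\otimes s)(f_1y-\varphi(y))=y$, and likewise $f_2x=y$. So $x\in E$ and $\varphi(x)=y$.

*It is locally finite.* Write $x\in E$ as $\sum_i a_i\otimes b_i$, with the $b_i$ linearly independent. We have
$$\sum_i f(a_i)\otimes b_i=\sum_i a_i\otimes f(b_i).$$
Applying functionals dual to the $b_i$ in the second factor shows that $f$ preserves the span of the $a_i$. Hence all the vectors $\varphi^m(x)=\sum_i f^m(a_i)\otimes b_i$ lie in one finite-dimensional space.

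If $E$ were finitely generated, local finiteness and equivariance would give a nonzero polynomial annihilating $\varphi$. Write it as $t^mg(t)$ with $g(0)\ne0$. Surjectivity of $\varphi$ gives $g(\varphi)=0$, so $\varphi$ is injective. This is a contradiction. ∎

## 3. Generic derived ordinary parts

In §§3–4 we take $k=\mathbb F_q$, $G=\mathrm{PGL}_n(F)$ and $K=\mathrm{PGL}_n(\mathcal O_F)$.

Let $B=TN$ and $B^-=TN^-$ be the upper and lower triangular Borel subgroups. Let $T_0,N_0,N_0^-$ be the intersections of $T,N,N^-$ with $K$, and put $N_1=\ker(N_0\to N(\mathbb F_q))$. Write $T_0=\mathbb T\times T_1$, where $\mathbb T\cong T(\mathbb F_q)$ and $T_1$ is pro-$p$. Smooth characters $T_0\to k^\times$ are the same as characters of $\mathbb T$. There are finitely many, and every $k$-representation of $\mathbb T$ is a direct sum of them.

Let $\Lambda\subset T$ be the group of diagonal matrices whose entries are powers of $\varpi$. Put
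$$\Lambda^+=\{\lambda\in\Lambda:\lambda N_0\lambda^{-1}\subset N_0\},\qquad z=\operatorname{diag}(\varpi^{n-1},\dots,\varpi,1),$$
$$R^+=k[\Lambda^+],\qquad R=k[\Lambda]=R^+[z^{-1}],\qquad \mathcal K=\operatorname{Frac}R.$$

For a closed subgroup $H\subset N$ and a representation $\pi$ of $H$, define
$$D^i(H,\pi)=\varinjlim_{H'}H^i(H',\pi).$$
The colimit is over the compact open subgroups $H'\subset H$, along corestriction. This is a $\delta$-functor that commutes with direct sums.

If $\pi$ is a representation of $B$, then $T$ acts on $D^i(\pi):=D^i(N,\pi)$ by conjugation. The action of $T_0$ is smooth, since $T_0$ normalizes the cofinal subgroups $z^{-m}N_0z^m$. Put
$$D^i_{\rm gen}(\pi)=\mathcal K\otimes_RD^i(\pi).$$
This is a $\delta$-functor with values in smooth $\mathcal K$-representations of $T_0$.

The ring $R^+$ acts on $\pi^{N_0}$ by the Hecke action
$$\lambda*v=\sum_{u\in N_0/\lambda N_0\lambda^{-1}}u\lambda v ,$$
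which commutes with $T_0$. Identify $\pi^{z^{-m}N_0z^m}$ with $\pi^{N_0}$ by means of $z^m$. The transition maps then become $v\mapsto z*v$, so
$$D^0(\pi)=R\otimes_{R^+}\pi^{N_0}.$$
Call $v\in\pi^{N_0}$ *non-torsion* if its image in $D^0_{\rm gen}(\pi)$ is nonzero.

For locally admissible representations of $G$, the functor $D^i$ is Emerton's $H^i\mathrm{Ord}_B$; see [Ha2, §2.1]. We will apply it to non-admissible representations.

**Lemma 3.1.** *For $H\subset N$ closed and $\rho$ a representation of $H$, there is a canonical isomorphism $D^i(N,\operatorname{c-Ind}_H^N\rho)\cong D^i(H,\rho)$.*

*Proof.* For $N'\subset N$ compact open put $H'=H\cap N'$. The functions supported on $HN'$ form the $N'$-representation $\operatorname{Ind}_{H'}^{N'}\rho$, and these subspaces exhaust $\operatorname{c-Ind}_H^N\rho$. Cohomology of a profinite group commutes with filtered colimits. So by Shapiro's lemma
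$$D^i(N,\operatorname{c-Ind}_H^N\rho)=\varinjlim_{N'}H^i(N',\operatorname{Ind}_{H'}^{N'}\rho)=\varinjlim_{N'}H^i(H',\rho).$$
For $N'\subset N''$, the transition map $H^i(H',\rho)\to H^i(H'',\rho)$ is a morphism of universal $\delta$-functors on representations of $H''$. In degree $0$ it is $v\mapsto\sum_{h\in H''/H'}hv$. Hence it is corestriction. ∎

**Lemma 3.2.** *For a representation $\sigma$ of $K$, there is a $T$-equivariant isomorphism*
$$D^i(\operatorname{c-Ind}_K^G\sigma)\cong R\otimes_kH^i(N_0,\sigma).$$

*Proof.* By the Iwasawa decomposition, $\operatorname{c-Ind}_K^G\sigma=\bigoplus_{\lambda\in\Lambda}\lambda\cdot\operatorname{c-Ind}_{N_0}^N\sigma$. Each summand is stable under $T_0N$. Apply Lemma 3.1 with $H=N_0$. ∎

For a character $\chi$ of $T_0$, let $\tau_\chi=R\otimes\chi$, a representation of $T=\Lambda\times T_0$. The *universal principal series* is
$$\Pi_\chi=\operatorname{Ind}_{B^-}^G\tau_\chi .$$
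When $n=3$, write $\alpha,\beta$ for the simple roots and $\gamma$ for the highest root. We use the same letters for the corresponding characters of $\mathbb T$.

**Proposition 3.3.**

1. *If $n=2$ and $F\ne\mathbb Q_p$, then $D^1_{\rm gen}(\Pi_\chi)=0$.*
2. *If $n=3$ and $F=\mathbb Q_p$, the multiplicity of a character $\psi$ of $\mathbb T$ in $D^1_{\rm gen}(\Pi_\chi)$ is at most the number of $\delta\in\{\alpha,\beta\}$ with $\psi=s_\delta(\chi)\delta^{-1}$.*

*Proof.* The Bruhat decomposition $G=\bigsqcup_wB^-wN$ gives a finite $B$-stable filtration of $\Pi_\chi$ with graded pieces
$$\operatorname{c-Ind}_{H_w}^N\tau_\chi^w,\qquad H_w=N\cap w^{-1}N^-w .$$
Here $H_w$ acts trivially on $\tau_\chi^w$, and $t\in T$ acts on it through $wtw^{-1}$. By Lemma 3.1, the value of $D^1$ on this piece is $\tau_\chi^w\otimes D^1(H_w,k)$. This is zero if $H_w=1$.

Suppose that $\dim_{\mathbb Q_p}H_w\ge2$. We claim that, for $H'$ in a cofinal family, every continuous homomorphism $\eta:H'\to\mathbb F_p$ extends to a strictly larger compact open subgroup $H''$. There are two cases.

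- If $H_w\cong\mathbb Q_p^m$ is abelian, choose a $\mathbb Z_p$-basis of $H'$ whose last vector $e$ is killed by $\eta$. Take $H''=H'+\mathbb Z_p\,p^{-1}e$.
- Otherwise $H_w=N$ is the Heisenberg group over $\mathbb Q_p$. Take $H'=z^{-m}N_0z^m$. Its centre is its commutator subgroup, so it is killed by $\eta$. Take $H''=H'Z''$, where $Z''$ is a strictly larger compact open subgroup of the centre of $N$.

The corestriction of $\eta$ to $H''$ is $[H'':H']$ times the extension, which is zero. Thus $D^1(H_w,k)=0$. This proves (1).

In case (2), the remaining cells are those with $w=s_\delta$. Then $H_w\cong\mathbb Q_p$ is the root group of $\delta$. So $D^1(H_w,k)$ is a colimit of lines $\operatorname{Hom}(H',k)$, on which $\mathbb T$ acts by $\delta^{-1}$. This cell therefore contributes at most one $\mathcal K$-dimension, with character $s_\delta(\chi)\delta^{-1}$. ∎

## 4. Self-similar compact inductions

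Let $I^-=N_1T_0N_0^-$ be the preimage of $B^-(\mathbb F_q)$ in $K$, and view $\chi$ as a character of $I^-$. Let $x_\chi$ be the standard generator of $\operatorname{Ind}_{I^-}^K\chi$. Put
$$e_\chi=\sum_{u\in N_0/N_1}ux_\chi,\qquad \sigma_\chi=k[K]e_\chi,\qquad X_\chi=\operatorname{c-Ind}_K^G\sigma_\chi .$$
We use these classical facts about finite reductive groups in defining characteristic ([CL]; [CE, Chapter 6]).

- **(W1)** If $\sigma$ is an irreducible representation of $K$, then $\sigma^{N_0}$ is a line, and it generates $\sigma$ under $N_0^-$.
- **(W2)** Each $\sigma_\chi$ is irreducible. For $\chi=1$ it is the Steinberg representation, whose restriction to $B(\mathbb F_q)$ is $\operatorname{Ind}_{T(\mathbb F_q)}^{B(\mathbb F_q)}1$.
- **(W3)** If $\chi\circ\delta^\vee\ne1$ for every simple root $\delta$, then $\sigma_\chi$ is the only irreducible $\sigma$ with $\sigma^{N_0}\cong\chi$.

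**Lemma 4.1.** *Let $\pi$ be a representation of $G$, and let $v\in\pi^{N_0}$ be a $\chi$-eigenvector for $T_0$. For $m\gg0$ there is a $G$-map $X_\chi\to\pi$ sending $e_\chi$ to $z^m*v$.*

*Proof.* Take $m\ge1$ so large that $z^{-m}N_0^-z^m$ fixes $v$. Then $z^mv$ is a $\chi$-eigenvector for the group
$$C=I^-\cap z^mKz^{-m}=(z^mN_0z^{-m})\,T_0\,N_0^- .$$
The map $N_1/z^mN_0z^{-m}\to I^-/C$ is bijective. Hence
$$v'=\sum_{u\in N_1/z^mN_0z^{-m}}uz^mv$$
is a $\chi$-eigenvector for $I^-$. The $K$-map $x_\chi\mapsto v'$ sends $e_\chi$ to $z^m*v$. Restrict it to $\sigma_\chi$ and apply Frobenius reciprocity. ∎

**Lemma 4.2.** *A $G$-map $X_\chi\to\pi$ that sends $e_\chi$ to a non-torsion vector is injective.*

*Proof.* We first recall a property of the Cartan decomposition, in which $\ge$ is the dominance order.

$(*)$ *If $u\in N$, $\lambda,\mu\in\Lambda^+$ and $u\lambda\in K\mu K$, then $\mu\ge\lambda$. Equality holds only if $u\in N_0$.*

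To see this, lift to $\mathrm{GL}_n$. The sum of the $j$ smallest exponents of $\mu$ is the least valuation of a $j\times j$ minor of $u\lambda$. The minors in the last $j$ columns are the corresponding minors of $u$, multiplied by the last $j$ diagonal entries of $\lambda$. Those minors of $u$ include $1$ and all entries above the diagonal in column $n-j+1$. This gives $(*)$.

Let $Y$ be the kernel of our map. By Lemma 3.2 and (W1), $D^0(X_\chi)$ is a free $R$-module generated by $e_\chi$. The hypothesis and left exactness give $D^0_{\rm gen}(Y)=0$.

Suppose that $Y\ne0$. Choose an irreducible $K$-subrepresentation $\sigma'\subset Y$ and a nonzero $y\in(\sigma')^{N_0}$. Write $X_\chi=\bigoplus_{g\in G/K}g\sigma_\chi$, with projections $\mathrm{pr}_g$. Choose $\lambda\in\Lambda^+$ maximal such that the support of $y$ meets $K\lambda K/K$.

The map $\mathrm{pr}_\lambda$ is nonzero on $\sigma'$, since $\sigma'$ is $K$-stable. It is $N_0^-$-equivariant, since $N_0^-\subset\lambda K\lambda^{-1}$. By (W1), $\mathrm{pr}_\lambda(y)\ne0$.

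Let $m\geq0$ and $u\in N_0$. If $uz^my$ has a nonzero component at $z^m\lambda K$, then $(z^{-m}u^{-1}z^m)\lambda K$ lies in the support of $y$. By $(*)$ and the maximality of $\lambda$, this forces $u\in z^mN_0z^{-m}$. Therefore
$$\mathrm{pr}_{z^m\lambda}(z^m*y)=z^m\,\mathrm{pr}_\lambda(y)\ne0 .$$
So $y$ has nonzero image in the free module $D^0(X_\chi)$, and is non-torsion. This contradicts $D^0_{\rm gen}(Y)=0$. ∎

Let $U$ be the $G$-automorphism of $\Pi_\chi$ induced by multiplication by $z$ on $\tau_\chi$.

**Lemma 4.3.** *There is an embedding $X_\chi\subset\Pi_\chi$ such that $UX_\chi\subset X_\chi$ and $\Pi_\chi=\bigcup_{m\geq0}U^{-m}X_\chi$.*

*Proof.* For $\Omega\subset N$ compact open and $a\in\tau_\chi$, let $\phi_{\Omega,a}\in\Pi_\chi$ be the function supported on $B^-\Omega$ with value $a$ on $\Omega$. For $t\in T$ and $u\in N$ we have
$$t\phi_{\Omega,a}=\phi_{t\Omega t^{-1},ta},\qquad u\phi_{\Omega,a}=\phi_{\Omega u^{-1},a}.$$
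It follows that $r*\phi_{N_0,a}=\phi_{N_0,ra}$ for $r\in R^+$. Thus $\phi_{N_0,1}$ is a non-torsion $\chi$-eigenvector.

Lemmas 4.1 and 4.2 give an embedding $X_\chi\to\Pi_\chi$. After composing with a power of $U^{-1}$, it sends $e_\chi$ to $\phi_{N_0,1}$. Since $U\phi_{N_0,1}=z*\phi_{N_0,1}$, we have $UX_\chi\subset X_\chi$.

The union $\bigcup_m U^{-m}X_\chi$ contains $\phi_{N_0,a}$ for every $a$. By the displayed formulas it contains every function supported in $B^-N$. The $G$-translates of these functions span $\Pi_\chi$. ∎

Write $\chi\rightsquigarrow\psi$ if $X_\psi$ embeds in the quotient of $X_\chi$ by some nonzero subrepresentation.

**Proposition 4.4.** *Suppose that the multiplicity of $\psi$ in the $\mathbb T$-representation $H^1(N_0,\sigma_\chi)$ exceeds its multiplicity in $D^1_{\rm gen}(\Pi_\chi)$. Then $\chi\rightsquigarrow\psi$.*

*Proof.* Put $\pi=\Pi_\chi/X_\chi$. By Lemma 3.2 there is a $T_0$-equivariant exact sequence
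$$D^0_{\rm gen}(\pi)\longrightarrow\mathcal K\otimes_kH^1(N_0,\sigma_\chi)\longrightarrow D^1_{\rm gen}(\Pi_\chi).$$
So the $\psi$-eigenspace of $\mathbb T$ in $D^0_{\rm gen}(\pi)$ is nonzero. The pro-$p$ group $T_1$ acts smoothly on it and therefore fixes a nonzero vector. After clearing denominators, this vector is the image of a non-torsion $v\in\pi^{N_0}$.

The vectors $tv-\psi(t)v$, for $t\in T_0$, are finite in number and torsion. So one nonzero $r\in R^+$ kills them all. Then $r*v$ is a non-torsion $\psi$-eigenvector for $T_0$, and Lemmas 4.1 and 4.2 give an embedding $X_\psi\hookrightarrow\pi$.

As $X_\psi$ is finitely generated, Lemma 4.3 shows that its image lies in
$$U^{-m}X_\chi/X_\chi\cong X_\chi/U^mX_\chi$$
for some $m$. Finally $U^mX_\chi\ne0$. ∎

### Proof of Theorem B

If $\chi\rightsquigarrow\psi$, then every subquotient of $X_\psi$ has the form $W/Y$ with $0\ne Y\subset W\subset X_\chi$. Each $X_\chi$ is finitely presented by (F2). Hence $X_\chi$ is self-similar as soon as $\chi$ lies on a cycle
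$$\chi\rightsquigarrow\chi_1\rightsquigarrow\cdots\rightsquigarrow\chi .$$

**(1)** Let $n=2$ and $F\ne\mathbb Q_p$. We claim that $H^1(N_0,\sigma_\chi)\ne0$ for every $\chi$. Since $\sigma_\chi^{N_0}$ is a line, there is an $N_0$-embedding $\sigma_\chi\hookrightarrow C^\infty(N_0,k)$ that is bijective on invariants. Its cokernel is nonzero, as $\sigma_\chi$ is finite-dimensional. So the cokernel has nonzero invariants, and these inject into $H^1(N_0,\sigma_\chi)$.

By Propositions 3.3(1) and 4.4, for every $\chi$ there is a $\psi$ with $\chi\rightsquigarrow\psi$. There are finitely many characters, so there is a cycle.

**(2)** Let $n=3$ and $F=\mathbb Q_p$. We show that $1\rightsquigarrow\gamma^{-1}\rightsquigarrow1$.

*First arrow.* By (W2) and Shapiro's lemma, $H^1(N_0,\sigma_1)\cong\operatorname{Hom}(N_1,k)$ as $\mathbb T$-representations. The three maps
$$u\longmapsto p^{-1}u_{ij}\bmod p\qquad(1\le i<j\le3)$$
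are linearly independent homomorphisms on $N_1$. Their characters are $\alpha^{-1}$, $\beta^{-1}$ and $\gamma^{-1}$. By Proposition 3.3(2), $D^1_{\rm gen}(\Pi_1)$ accounts for at most $\alpha^{-1}$ and $\beta^{-1}$, counted with multiplicity. So $1\rightsquigarrow\gamma^{-1}$. If $p=2$, then $\mathbb T$ is trivial and this is already a cycle.

*Second arrow.* Let $p\ge3$ and $\chi=\gamma^{-1}$. For both simple roots $\delta$ we have $s_\delta(\chi)\delta^{-1}=\gamma^{-1}\ne1$. So the trivial character does not occur in $D^1_{\rm gen}(\Pi_\chi)$. It remains to find it in $H^1(N_0,\sigma_\chi)$.

Consider the restricted algebraic weight $\nu=(p-2)\gamma=(p-2,0,2-p)$. Let $L(\nu)$ be the simple module of highest weight $\nu$, and $\nabla(\nu)$ the dual Weyl module. The restriction of $L(\nu)$ to $\mathrm{PGL}_3(\mathbb F_p)$ is irreducible, and $\nu|_{\mathbb T}=\chi$. So $L(\nu)\cong\sigma_\chi$ by (W3).

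For a weight $(a,b,c)$ of $\mathrm{GL}_3$ with $0\le a-b\le p-2$, $0\le b-c\le p-2$ and $a-c>p-2$, there is an exact sequence [Her1, Proposition 3.18]
$$0\to L(a,b,c)\to\nabla(a,b,c)\to L(c+p-2,\,b,\,a-p+2)\to0 .$$
For $\nu$ it reads $0\to\sigma_\chi\to\nabla(\nu)\to k\to0$. The image of $1\in k$ under the connecting map is a $\mathbb T$-invariant class in $H^1(N_0,\sigma_\chi)$.

Suppose that this class is zero. Then $1$ lifts to an $N(\mathbb F_p)$-invariant vector $h\in\nabla(\nu)$. By averaging we may take $h$ to be $\mathbb T$-invariant.

The weights of $\nabla(\nu)$ have length at most $(p-2)|\gamma|$. The character lattice of $T$ is the root lattice, so a nonzero weight that is trivial on $\mathbb T$ has length at least $(p-1)|\gamma|$. Hence $h$ has weight zero.

For a positive root $\delta$, with root subgroup $u_\delta$, write $u_\delta(t)h=\sum_it^ih_i$ with $h_i$ of weight $i\delta$. By the same bound, this polynomial in $t$ has degree at most $p-2$. It is constant on $\mathbb F_p$, so it is constant. Thus $h$ is fixed by the algebraic group $N$. But the $N$-fixed vectors of $\nabla(\nu)$ have weight $\nu\ne0$, a contradiction.

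So the class is nonzero, and Proposition 4.4 gives $\gamma^{-1}\rightsquigarrow1$. ∎

## 5. Parabolic induction and the proof of Theorem A

Now let $k$ be any field of characteristic $p$, and $G$ the group of $F$-points of a connected reductive group. Let $MN$ and $P^-=MN^-$ be opposite parabolic subgroups. Write $\operatorname{Ind}=\operatorname{Ind}_{P^-}^G$. This functor is exact and faithful. It commutes with directed unions, because $P^-\backslash G$ is compact.

**Lemma 5.1.** *Let $\tau$ be a representation of $M$ on which the centre of $M$ acts trivially. Then $\operatorname{Ind}\tau$ is finitely generated if and only if $\tau$ is. If $\tau$ is finitely presented, so is $\operatorname{Ind}\tau$.*

*Proof.* We may assume $M\ne G$. If $\operatorname{Ind}\tau$ is finitely generated, it equals $\operatorname{Ind}\tau'$ for some finitely generated $\tau'\subset\tau$, and then $\tau'=\tau$.

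For the other assertions we use Iwahori factorizations [Cas, §1.4]. There are a central element $z\in M$ and arbitrarily small compact open subgroups $J=J^-J^0J^+\subset G$, with factors in $N^-$, $M$ and $N$, such that:

- the groups $J_m^+=z^mJ^+z^{-m}$ decrease to $\{1\}$;
- the groups $J_m^-=z^mJ^-z^{-m}$ increase to $N^-$.

Put $\tau_J=k[M/J^0z^{\mathbb Z}]$. It suffices to prove that $\operatorname{Ind}\tau_J$ is finitely presented. Indeed, any finitely generated representation on which $z$ acts trivially is a quotient of some $\tau_J^{\oplus r}$, so its induction is finitely generated. If $\tau$ is finitely presented, this applies also to the kernel of $\tau_J^{\oplus r}\to\tau$, by (F1).

For a closed subgroup $S\subset G$, let $C(S)=C_c^\infty(S\backslash G,k)$. If $S$ is open in $S'$, summation over $S\backslash S'$ gives a surjective $G$-map $\operatorname{tr}:C(S)\to C(S')$. These maps are transitive. Put
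$$J_m=z^mJz^{-m},\qquad H_m=J_m^-J^0,\qquad H=N^-J^0=\bigcup_mH_m .$$
For $l\ge m$ we have $J_m\cap J_l=H_mJ_l^+$, and the map $H_m\backslash H_l\to(J_m\cap J_l)\backslash J_l$ is bijective. So $\operatorname{tr}:C(H_m)\to C(H_l)$ sends $C(J_m\cap J_l)$ into $C(J_l)$. In particular it sends $C(J_m)$ into $C(J_l)$, and we obtain a map
$$\varinjlim_m C(J_m)\longrightarrow C(H).\tag{5.1}$$

The map (5.1) is surjective. Indeed $C(H_0)\to C(H)$ is surjective, and each element of $C(H_0)$ lies in $C(J_0\cap J_l)$ for $l$ large.

It is also injective. Let $\phi\in C(J_m)$ have compact support $\Omega\subset G$, and choose $l\ge m$ with $\Omega\Omega^{-1}\cap H\subset H_l$. The traces of $\phi$ to $H_l$ and to $H$ agree on $\Omega$. The first is left $H_l$-invariant and supported on $H_l\Omega$. So it vanishes if the second does.

Define $(\ell\phi)(g)=\phi(z^{-1}g)$. This gives isomorphisms $C(J_m)\to C(J_{m+1})$ and an automorphism of $C(H)$, all compatible with traces. Let $\theta\in\operatorname{End}_GC(J)$ be the transition map $C(J_0)\to C(J_1)$ followed by $\ell^{-1}$. Then (5.1) identifies $C(H)$ with the colimit of
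$$C(J)\xrightarrow{\theta}C(J)\xrightarrow{\theta}\cdots,$$
and $\ell^{-1}$ acts as $\theta$ on each term. Therefore
$$C(J)/(\theta-1)C(J)\ \cong\ C(H)/(\ell^{-1}-1)C(H)\ \cong\ C(Hz^{\mathbb Z})\ \cong\ \operatorname{Ind}\tau_J .$$
The middle isomorphism holds because $H\backslash G\to Hz^{\mathbb Z}\backslash G$ is a covering with group $\mathbb Z$. The last is transitivity of compact induction. The left side is finitely presented, since $C(J)\cong k[G/J]$. ∎

### Proof of Theorem A

Let $n=2$ in case (1) and $n=3$ in case (2). Theorem B gives a self-similar representation of $\mathrm{PGL}_n(F)$ over $\mathbb F_q$. Restrict scalars to $\mathbb F_p$ and extend them to $k$. The result is a self-similar $k$-representation $V$.

Proposition 2.1 and (F2) give an exact sequence of representations of $\mathrm{PGL}_n(F)^2$
$$0\to E\to W\otimes W\xrightarrow{\ \Delta\ }V\otimes V .$$
Here $V\otimes V$ is finitely presented, $W\otimes W$ is finitely generated, and $E$ is not finitely generated.

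Let $M\subset G$ be a Levi subgroup of type $A_{n-1}\times A_{n-1}$. The map $M\to\mathrm{PGL}_n(F)^2$ to its adjoint group is open, with image of finite index. Its kernel is the centre of $M$, which is compactly generated. For $G=\mathrm{GL}_d(F)$ with $d\geq 2n$, one takes $M=\mathrm{GL}_n(F)^2\times(F^\times)^{d-2n}$, and the map is surjective.

View the sequence as one of $M$-representations. By (F2), $V\otimes V$ is still finitely presented and $W\otimes W$ is still finitely generated. Clearly $E$ is still not finitely generated. By Lemma 5.1, the same three statements hold for the terms of
$$0\to\operatorname{Ind}E\to\operatorname{Ind}(W\otimes W)\xrightarrow{\operatorname{Ind}\Delta}\operatorname{Ind}(V\otimes V).$$

The image of $\operatorname{Ind}\Delta$ is thus a finitely generated subrepresentation of the finitely presented representation $\operatorname{Ind}(V\otimes V)$. By (F1), it is not finitely presented. The centre of $G$ lies in the centre of $M$, so it acts trivially. ∎

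### Proof of Corollary C

Let $f:W\to V$ exhibit the self-similarity of Theorem B(2), with scalars extended to $k$. Put $Y_0=0$ and $Y_{m+1}=f^{-1}(Y_m)$. Since $f$ is surjective and $Y_1\ne0$, the $Y_m$ form a strictly increasing chain in $V$.

Inflate to $M=\mathrm{GL}_3(\mathbb Q_p)\times(\mathbb Q_p^\times)^{d-3}$ and induce. The $\operatorname{Ind}Y_m$ form a strictly increasing chain in $\operatorname{Ind}V$, which is finitely generated by Lemma 5.1. ∎
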